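# Equal Cuts is PPP-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph on $n+1$ vertices has $2^n$ cuts. If its edges have positive integer weights totalling less than $2^n-1$, then two cuts have the same weight. We show that EQUAL CUTS, the problem of finding two such cuts, is PPP-complete. To our knowledge it is the first PPP-complete problem whose input contains neither a circuit nor a system of side constraints in which gates can be written. On trees it is Papadimitriou's problem EQUAL SUBSETS. We do not settle that case, but we show that EQUAL SUBSETS becomes PPP-complete when the square of a second subset sum is added to the value of each subset.

**Keywords:** Computational complexity; TFNP; pigeonhole principle

## 1 Introduction

Problems in TFNP [MP91] always have a solution, and they are classified by the argument that guarantees one. A class obtained in this way is defined by a problem about Boolean circuits. It becomes a useful tool once it has a complete problem that can be stated without them. For the four best-known classes the position is as follows.

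- PLS rests on the existence of local optima. It captures the search for a locally maximal cut in a weighted graph [SY91].
- PPAD rests on a parity argument in directed graphs. It captures Nash equilibrium [DGP09, CDT09].
- PPA rests on the undirected parity argument. It captures consensus halving and necklace splitting [FG18, FG19].
- PPP rests on the pigeonhole principle [Pap94]. It contains PPAD, the inversion of permutations, and the search for collisions in hash functions.

PPP has lacked a comparably plain complete problem. The standing candidate is EQUAL SUBSETS, also called EQUAL SUMS [Pap94]: given $n$ positive integers whose sum is less than $2^n-1$, find two subsets with the same sum. When Filos-Ratsikas and Goldberg gave PPA its first natural complete problem, they expressed the hope that problems of this kind would do the same for PPP [FG18].

We prove this for the generalisation of EQUAL SUBSETS from trees to graphs. In EQUAL CUTS we are given a graph on $n+1$ vertices whose positive integer edge weights total less than $2^n-1$, and we must find two cuts of equal weight.

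**Theorem 1.1.** *EQUAL CUTS is PPP-complete.*

So the weight of a cut captures PPP, as it captures PLS. For PLS one seeks a cut that no single move improves, and for PPP one seeks a tie. The same method shows that very little needs to be added to EQUAL SUBSETS to make it complete.

**Theorem 1.2.** *Given a function $v$ on the subsets of $[n]$ with $v([n])<2^n-1$, it is PPP-complete to find $S\ne S'$ with $v(S)=v(S')$. This holds for each of the following kinds of function, specified by non-negative integers written in binary.*

1. $v(S)=\big(\sum_{i\in S}a_i\big)^2+\sum_{i\in S}b_i$.
2. $v(S)=\prod_{i\in S}a_i+\sum_{i\in S}b_i$, *where every $a_i\ge1$.*
3. *$v(S)$ is the total weight of $\bigcup_{i\in S}U_i$, where $U_1,\dots,U_n$ are subsets of a weighted ground set and each element lies in at most two of them.*

EQUAL SUBSETS is the case $a_i=0$ of item 1, and the case of disjoint sets in item 3. We do not prove that EQUAL SUBSETS itself is PPP-complete. That question remains open.

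### 1.1 Related work

The closest earlier result is due to Sotiraki, Zampetakis and Zirdelis [SZZ18]. They gave the first PPP-complete problem with no explicit circuit in its input, a constrained version of the Short Integer Solution problem. Its pigeons are the binary solutions of a system $Gx=b$, where $G$ has a special form that makes the system easy to solve. Their reduction writes the gates of a circuit into the rows of $G$. In EQUAL CUTS there is no such system. Every subset is a pigeon, and the only condition on the input is a bound on the sum of its numbers.

Further PPP-complete problems come from Blichfeldt's theorem [SZZ18], from discrete logarithms [HV21], and from extremal combinatorics [BFHRS23]. These have circuits in their input. Ban et al. [BJPPR19] reduced EQUAL SUBSETS to the search problem for Minkowski's theorem, and conjectured that the latter is PPP-complete. For algorithms for EQUAL SUBSETS, see [JW24, CDSW26].

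Liao, Sotiraki and Zampetakis [LSZ26] recently showed that the defining problem of PPP stays complete when each output bit depends on at most four input bits. A statement of this type is our starting point, and we claim no novelty for it. Their proof uses the randomized encodings of Ishai and Kushilevitz [IK00] and of Applebaum, Ishai and Kushilevitz [AIK06].

Those encodings reach algebraic degree three, whereas the weight of a cut has degree two. Over a finite field, degree two does not suffice for perfect encodings of general functions [IK00]. Our main step gets down to degree two by using Boolean variables with arithmetic modulo a large power of 2. It relies on a modulus-amplifying polynomial, of the kind used by Toda [Tod91] and by Beigel and Tarui [BT94].

### 1.2 Overview of the proof

In an NP-hardness proof for a cut problem, a target weight forces every gate of a circuit to be evaluated correctly. A collision problem has no target. Equality of two weights can force two assignments to make *the same mistakes*, but it does not force them to make none. Nor is there room for penalty terms, since the number of holes must stay below the number of pigeons. We therefore let mistakes happen and cancel their effect.

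We start from a map in which every output bit depends on at most five input bits. Read as an integer, its output is a linear combination of parities. So it is enough to express, using quadratic congruences, how much each parity $\pi$ differs between two colliding assignments.

For this we introduce a bit $s$ that is meant to equal $\pi$. One linear congruence ensures that $s$ is right in both assignments or wrong in both. Which case holds is recorded by the parity of a linear form $e$, and the difference in $\pi$ is $(-1)^e$ times the difference in $s$.

Although $e$ is built from variables that differ between the two assignments, its residue is the same in both. This lets a single quadratic congruence multiply a difference by $e$. A chain of such congruences multiplies it by any polynomial in $e$, and modulo $2^K$ the sign $(-1)^e$ is a polynomial of degree $K^2$. Each congruence comes with $K$ new bits, so it multiplies the pigeons and the holes by the same factor.

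Finally we pack all the congruences into the edge weights of one graph. Packing wastes some holes. We make the waste a tiny fraction of the range by attaching long binary numbers to the graph as leaves.

## 2 Preliminaries

All reductions are deterministic polynomial-time many-one reductions. We write $[n]=\{1,\dots,n\}$.

### 2.1 The Equal Cuts problem

**Definition 1.** An instance of EQUAL CUTS is a graph on the vertices $\{0,1,\dots,n\}$, with positive integer edge weights written in binary, whose total $W$ satisfies $W<2^n-1$. For $S\subseteq[n]$, let $\mathrm{cut}(S)$ be the total weight of the edges with exactly one endpoint in $S$. A solution is a pair $S\neq S'$ with $\mathrm{cut}(S)=\mathrm{cut}(S')$.

We call vertex $0$ the *root*. Keeping it outside $S$ ensures that each cut is counted once. In a tree, every set of edges is the edge set of exactly one cut, so EQUAL CUTS on trees is EQUAL SUBSETS.

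### 2.2 The Pigeonhole Circuit problem

**Definition 2** [Pap94]. An instance of PIGEONHOLE CIRCUIT is a circuit $C:\{0,1\}^k\to\{0,1\}^k$. A solution is either a string $u$ with $C(u)=0^k$, or a pair $u\ne u'$ with $C(u)=C(u')$. PPP is the class of total search problems that reduce to it.

EQUAL CUTS is in PPP. The circuit that maps $S$ to the $n$-bit number $\mathrm{cut}(S)+1$ never outputs zero, so its solutions are pairs of equal cuts. The same argument applies to the problems of Theorem 1.2, since those functions are non-negative and monotone.

### 2.3 Quadratic systems

**Definition 3.** A *quadratic system* consists of integer polynomials $Q_1,\dots,Q_h$ of degree at most two in $N$ Boolean variables, together with positive integer moduli $\Lambda_1,\dots,\Lambda_h$. A *collision* is a pair of distinct assignments on which $Q_i$ takes congruent values modulo $\Lambda_i$, for every $i$. The *ratio* of the system is $\Lambda_1\cdots\Lambda_h/2^N$.

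A system of ratio less than 1 has a collision. Since the ratio is a multiple of $2^{-N}$, we have the following.

**Observation 2.1.** *If a system in $N$ variables has ratio $\theta<1$, then $(1+2^{-N})\,\theta<1$.*

A *word of length $K$* is an integer in $[0,2^K)$ whose binary digits are $K$ new Boolean variables. It is a linear form in those variables. When two assignments are being compared, a prime marks values under the second one, and $\Delta f=f-f'$.

### 2.4 Organization of the paper

Section 3 reduces PIGEONHOLE CIRCUIT to a local version. Section 4 constructs the instance of EQUAL CUTS, and Section 5 proves that the construction is correct. Section 6 proves Theorem 1.2 and treats instances with many more pigeons than holes.

## 3 Reducing from PIGEONHOLE CIRCUIT to LOCAL PIGEONHOLE

Call a map *local* if each output bit is an explicitly given function of at most five input bits. LOCAL PIGEONHOLE is PIGEONHOLE CIRCUIT restricted to local maps. The next lemma follows from [LSZ26]. We include a short direct proof, in which a chain of bits is cut by any incorrect gate, much as in Kari's construction for cellular automata [Kar94].

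**Lemma 3.1.** *PIGEONHOLE CIRCUIT reduces to LOCAL PIGEONHOLE.*

*Proof.* We may assume that $C$ consists of NAND gates $1,\dots,L$ in topological order, and that each of its $k$ outputs is a gate. The input of the new map $F$ consists of a string $u\in\{0,1\}^k$, claimed gate values $w\in\{0,1\}^L$, and strings $v_0,\dots,v_L\in\{0,1\}^k$.

Let $b_g$ be the XOR of $w_g$ with the NAND of the two inputs of gate $g$, as read from $u$ and $w$. Let $\mathrm{out}(w)$ be the claimed values of the output gates. The output of $F$ is
$$
b_1,\dots,b_L,\qquad v_0\oplus u\oplus\mathrm{out}(w),\qquad v_g\oplus(1-b_g)\,v_{g-1}\ \ (g\in[L]),\qquad u\oplus v_L .
$$
This map is local, and it has $k+L+k(L+1)$ input bits and the same number of output bits. Note that $u$ and $b$ determine $w$, by induction along the gates. If $b=0$ then $\mathrm{out}(w)=C(u)$.

Suppose the output is zero. Then $b=0$, so $v_L=v_0=u\oplus C(u)$. The last block of the output is then $C(u)$, so $C(u)=0^k$.

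Suppose two distinct inputs have the same output, and write $\delta$ for the XOR of corresponding values. Then $b=b'$, and
$$
\delta v_0=\delta u\oplus\delta\,\mathrm{out}(w),\qquad \delta v_g=(1-b_g)\,\delta v_{g-1},\qquad \delta u=\delta v_L .
$$
If $u=u'$, then $w=w'$ and every $\delta v_g$ vanishes, so the inputs coincide. Hence $u\neq u'$, and $\delta v_L\ne0$. This forces $b=0$. We get $\delta u=\delta v_0=\delta u\oplus C(u)\oplus C(u')$, so $C(u)=C(u')$. ∎

## 4 Construction of the Equal Cuts Instance

Let $F:\{0,1\}^m\to\{0,1\}^\ell$ be a local map, and let $M\ge2^\ell-1$ be an odd integer. Define
$$
P(x)=\sum_{i=1}^{\ell}2^{i-1}F_i(x)\in[0,M].
$$
We build a graph in which any two equal cuts yield $x\ne x'$ with $P(x)\equiv P(x')\pmod M$. For Theorem 1.1 we will take $\ell=m$ and $M=2^m-1$. The three lemmas stated in this section are proved in Section 5.

### 4.1 Useful gadgetry

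For $T\subseteq[m]$, let $\pi_T(x)\in\{0,1\}$ be the parity of $\sum_{a\in T}x_a$.

**Observation 4.1.** *One can compute in polynomial time sets $T_1,\dots,T_p\subseteq[m]$ and integers $\alpha_1,\dots,\alpha_p$ such that*
$$
16P(x)=16P(0)+\sum_{j=1}^p\alpha_j\,\pi_{T_j}(x).
$$

*Proof.* A Boolean function $f$ of at most five variables has a Fourier expansion $f=\sum_T\hat f(T)(1-2\pi_T)$, in which each $32\hat f(T)$ is an integer. Hence $16f=16f(0)-\sum_{T\neq\emptyset}32\hat f(T)\,\pi_T$. Apply this to each $F_i$. ∎

Set $c=2M+1$. Let $K$ be the least integer with $2^K\ge16cM$, and put $q=2^K$ and $D=K^2$. Define the integer polynomial
$$
\sigma(X)=2\,(1-X^K)^K-1=\sum_{i=0}^{D}\sigma_iX^i .
$$

**Observation 4.2.** *For every integer $e$, we have $\sigma(e)\equiv(-1)^e\pmod q$.*

*Proof.* If $e$ is even then $e^K\equiv0\pmod q$, so $\sigma(e)\equiv1$. If $e$ is odd then $1-e^K$ is even, so its $K$-th power vanishes modulo $q$, and $\sigma(e)\equiv-1$. ∎

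### 4.2 The quadratic system

The variables are $x_1,\dots,x_m$ and the digits of the following words:

- for each $j\in[p]$, words $y_j$ and $r_{j,1},\dots,r_{j,D}$, each of length $K$;
- one word $z$ of length $K+1$.

Let $s_j$ be the least significant digit of $y_j$, and write $r_{j,0}=s_j$. Define the linear forms
$$
e_j=y_j+\sum_{a\in T_j}x_a,\qquad\qquad V=\sum_{j=1}^p\alpha_j\sum_{i=0}^D\sigma_i\,r_{j,i}.
$$
The system consists of the following polynomials and moduli.

| | Polynomial | Modulus | Range of indices |
|---|---|---|---|
| (E) | $e_j$ | $q$ | $j\in[p]$ |
| (R) | $r_{j,i}-e_j\,r_{j,i-1}$ | $q$ | $j\in[p],\ i\in[D]$ |
| (Z) | $cV+Mz$ | $cq$ | |

Each polynomial has degree at most two, and the system can be written down in polynomial time.

**Lemma 4.3.** *This system has ratio $(2M+1)/2^{m+1}$. Every collision satisfies $x\neq x'$ and $P(x)\equiv P(x')\pmod M$.*

### 4.3 Merging the congruences

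We next replace any quadratic system $(Q_i,\Lambda_i)_{i\in[h]}$ in $N$ variables by a single congruence with an odd modulus.

Make each $Q_i$ multilinear, delete its constant term, and reduce its coefficients into $[0,\Lambda_i)$. This does not change the collisions, and now $0\le Q_i\le N^2\Lambda_i$. Let $J$ be least with $2^J\ge h(N^2+1)2^{N+1}$, and add words $\rho_1,\dots,\rho_h$ of length $J$. Let $\gamma_i$ be the least odd integer that is at least $\Lambda_i(2^J+N^2)$. Define
$$
Q=\sum_{i=1}^h\gamma_1\cdots\gamma_{i-1}\,(Q_i+\Lambda_i\rho_i),\qquad\qquad\Lambda=\gamma_1\cdots\gamma_h .
$$

**Lemma 4.4.** *The ratio of the system $(Q,\Lambda)$ is at most $1+2^{-N}$ times the ratio of the original system. Each of its collisions restricts to a collision of the original system.*

### 4.4 The graph

We describe the last step in a general form, which we use again in Section 6. Let $(Q,\Lambda)$ be a single congruence. We now write $\xi\in\{0,1\}^N$ for an assignment to all of its variables. Suppose we have *features* $\varphi_0,\dots,\varphi_{t-1}:\{0,1\}^N\to\{0,\dots,B\}$, where $B\geq1$, and integers $\lambda_j\in[0,\Lambda)$ with
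$$
Q(\xi)\equiv\sum_{j=0}^{t-1}\lambda_j\varphi_j(\xi)\pmod\Lambda\qquad\text{for all }\xi. \tag{1}
$$

Put $\eta=2^{-N-2}$. Let $K_1$ be least with $2^{K_1}\ge2tB/\eta$, and let $K_2$ be least with $2^{K_2}\ge t2^{K_1}/\eta$. Add words $d_0,\dots,d_{t-1}$ of length $K_1$ and a word $d$ of length $K_2$. There are now $n=N+tK_1+K_2$ variables. With $\beta=2^{K_1}+B$, define
$$
A=\sum_{j=0}^{t-1}\beta^jd_j+\beta^t\Big(\Lambda d+\sum_{j=0}^{t-1}\lambda_jd_j\Big),\qquad\qquad G=\sum_{j=0}^{t-1}\beta^j\varphi_j(\xi)+A .
$$
Here $A$ is a linear form in the new variables, with positive coefficients. It is computed from $N,t,B,\Lambda$ and the $\lambda_j$ in time polynomial in $N$, $t$, $\log B$ and $\log\Lambda$. Let
$$
\overline G=B\sum_{j=0}^{t-1}\beta^j+\max A,
$$
which is an upper bound on $G$.

**Lemma 4.5.** *We have $(\overline G+1)/2^n\le(1+2^{-N})\,\Lambda/2^N$. Any two distinct assignments with the same value of $G$ restrict to a collision of $(Q,\Lambda)$.*

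To obtain a graph, take $(Q,\Lambda)$ from Section 4.3. As features take the variables $\xi_a$ and the functions $\xi_a\oplus\xi_b$ for $a<b$, so that $B=1$. Since $\Lambda$ is odd,
$$
\xi_a\xi_b\equiv\tfrac{\Lambda+1}{2}\,\big(\xi_a+\xi_b-(\xi_a\oplus\xi_b)\big)\pmod\Lambda .
$$
As $Q$ has no constant term, this gives coefficients $\lambda_j$ satisfying (1).

The graph has the root and one vertex for each of the $n$ variables. Its edges are as follows.

- If $\varphi_j=\xi_a$, an edge of weight $\beta^j$ joins $a$ to the root.
- If $\varphi_j=\xi_a\oplus\xi_b$, an edge of weight $\beta^j$ joins $a$ to $b$.
- Each new variable is joined to the root by an edge whose weight is its coefficient in $A$.

If $S$ is the set of variables that an assignment sets to 1, then $\mathrm{cut}(S)$ is the value of $G$ on that assignment. The total weight is $W=\overline G$.

## 5 Proof of the Reduction

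We begin with the main lemma.

*Proof of Lemma 4.3.* There are $m+pK(D+1)+K+1$ variables, and the product of the moduli is $q^{p(D+1)}\cdot cq$. So the ratio is $c/2^{m+1}$, as claimed. Now consider a collision.

*Step 1: the difference in $s_j$ is correct up to a sign.* By (E), $e_j\equiv e_j'\pmod q$. In particular $e_j$ and $e_j'$ have the same parity. The definition of $e_j$ gives $s_j\equiv e_j+\pi_{T_j}(x)\pmod2$. So if $e_j$ is even, then $s_j=\pi_{T_j}$ under both assignments. If $e_j$ is odd, then $s_j=1-\pi_{T_j}$ under both. In either case
$$
\Delta\pi_{T_j}=(-1)^{e_j}\,\Delta s_j . \tag{2}
$$

*Step 2: the chain computes the sign.* By (R) and (E),
$$
\Delta r_{j,i}\equiv e_jr_{j,i-1}-e_j'r_{j,i-1}'\equiv e_j\,\Delta r_{j,i-1}\pmod q .
$$
By induction, $\Delta r_{j,i}\equiv e_j^{\,i}\,\Delta s_j\pmod q$ for $0\le i\le D$. Observation 4.2 and (2) give
$$
\sum_{i=0}^D\sigma_i\,\Delta r_{j,i}\equiv\sigma(e_j)\,\Delta s_j\equiv\Delta\pi_{T_j}\pmod q .
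$$
Multiplying by $\alpha_j$, summing over $j$, and using Observation 4.1, we obtain
$$
\Delta V\equiv16\,\Delta P\pmod q. \tag{3}
$$

*Step 3: passing from modulus $q$ to modulus $M$.* By (3), $c\,\Delta V\equiv16c\,\Delta P\pmod{cq}$. So (Z) gives
$$
16c\,\Delta P+M\,\Delta z\equiv0\pmod{cq}.
$$
We have $|\Delta P|\le M$ and $|\Delta z|<2q$. The left side therefore has absolute value less than $16cM+2Mq\le q+2Mq=cq$. Hence
$$
16c\,\Delta P+M\,\Delta z=0. \tag{4}
$$
Since $M$ is odd and $c\equiv1\pmod M$, the numbers $16c$ and $M$ are coprime. So $M$ divides $\Delta P$.

*Step 4: the strings $x$ and $x'$ differ.* Suppose $x=x'$. Then (E) gives $y_j\equiv y_j'\pmod q$, so $y_j=y_j'$ and $\Delta s_j=0$. By Step 2, $r_{j,i}\equiv r_{j,i}'\pmod q$, so these words are equal too. Finally (4) gives $z=z'$. The two assignments would then be identical, a contradiction. ∎

*Proof of Lemma 4.4.* We use the inequality $(1+a)^h\le1+2ha$, which holds for $0\le ha\le1$. Since $\gamma_i\le\Lambda_i(2^J+N^2+1)$, and we added $hJ$ variables, the ratio is multiplied by at most
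$$
\Big(1+\frac{N^2+1}{2^J}\Big)^h\le1+2^{-N}.
$$

Each $Q_i+\Lambda_i\rho_i$ lies in $[0,\gamma_i)$. So $Q$ lies in $[0,\Lambda)$, and these numbers are its digits in the mixed radix $(\gamma_1,\dots,\gamma_h)$. In a collision the two values of $Q$ are therefore equal, and
$$
\Delta Q_i+\Lambda_i\,\Delta\rho_i=0\qquad\text{for every }i.
$$
Thus $\Delta Q_i\equiv0\pmod{\Lambda_i}$. If the original variables agreed, every $\Delta\rho_i$ would vanish as well, and the assignments would be identical. ∎

*Proof of Lemma 4.5.* Write
$$
G=\sum_{j=0}^{t-1}\beta^j(\varphi_j+d_j)+\beta^t\Big(\Lambda d+\sum_j\lambda_jd_j\Big).
$$
We have $\varphi_j+d_j\le B+2^{K_1}-1=\beta-1$, and the last bracket is at most $\Lambda(2^{K_2}+t2^{K_1})-1$. These bounds also hold with each $\varphi_j$ replaced by $B$. Hence $\overline G+1\le\beta^t\Lambda\,(2^{K_2}+t2^{K_1})$, and
$$
\frac{\overline G+1}{2^n}\le\frac{\Lambda}{2^N}\Big(1+\frac B{2^{K_1}}\Big)^t\Big(1+\frac{t2^{K_1}}{2^{K_2}}\Big)\le\frac\Lambda{2^N}(1+\eta)^2\le\frac\Lambda{2^N}\,(1+2^{-N}).
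$$

The numbers $\varphi_j+d_j$ are the lowest $t$ digits of $G$ in base $\beta$. So $\Delta G=0$ implies
$$
\Delta d_j=-\Delta\varphi_j\ \text{ for all }j,\qquad\qquad\Lambda\,\Delta d+\sum_j\lambda_j\,\Delta d_j=0 .
$$
Therefore $\sum_j\lambda_j\Delta\varphi_j\equiv0\pmod\Lambda$, and $\Delta Q\equiv0\pmod\Lambda$ by (1). If $\xi=\xi'$, the same equations force $\Delta d_j=0$ and $\Delta d=0$, so the assignments would be identical. ∎

*Proof of Theorem 1.1.* Membership was shown in Section 2.2. For hardness, by Lemma 3.1 we may start from a local map $F:\{0,1\}^m\to\{0,1\}^m$. Apply the construction with $M=2^m-1$. Each stage takes polynomial time.

By Lemma 4.3, the first system has ratio $1-2^{-m-1}<1$. By Lemma 4.4 and Observation 2.1, the merged system has ratio less than 1. By Lemma 4.5 and Observation 2.1, the graph satisfies $W+1<2^n$. So it is an instance of EQUAL CUTS.

Take any two distinct cuts of equal weight. By Lemmas 4.5, 4.4 and 4.3, their restrictions to the variables $x_1,\dots,x_m$ are strings $x\ne x'$ with $P(x)\equiv P(x')\pmod M$. Both values lie in $[0,M]$, so there are two cases. If they are equal, then $F(x)=F(x')$. Otherwise they are $0$ and $M$, and one of the two strings is mapped to $0^m$. In either case we have solved the instance $F$. ∎

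## 6 Equal Subsets Beyond Cuts

### 6.1 Squares, products and unions

*Proof of Theorem 1.2.* Membership was shown in Section 2.2. For hardness, the previous proof gives a congruence $(Q,\Lambda)$ in $N$ variables whose collisions solve a given instance of PIGEONHOLE CIRCUIT. Here $\Lambda<2^N$ is odd, and $Q$ has no constant term.

By Lemma 4.5 and Observation 2.1, it suffices to choose features satisfying (1) for which $G$ is a function of the required kind. Then $v([n])\le\overline G<2^n-1$, and any two sets of equal value give a collision.

For item 3, take the features $\xi_a$ and $\xi_a\vee\xi_b$. They give (1) because $\xi_a\xi_b=\xi_a+\xi_b-(\xi_a\vee\xi_b)$. Feature $\varphi_j$ becomes a ground element of weight $\beta^j$, which lies in the sets of the one or two variables that it mentions. Each new variable receives a private element, whose weight is its coefficient in $A$.

For items 1 and 2, put
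$$
\tau_a=a+(2N+1)a^2\quad(a\in[N]),\qquad H=2\tau_N+1,\qquad\mu_a=H+\tau_a .
$$
The sum $\tau_a+\tau_b$ determines $a+b$ and $a^2+b^2$, so it determines the unordered pair $a,b$, even when $a=b$. Moreover each $\mu_a$ lies in $(H,2H)$, each sum of two of them lies in $(2H,3H)$, and longer sums exceed $3H$. Let $X$ be an indeterminate.

For item 1, let $\varphi_j(\xi)$ be the coefficient of $X^j$ in $\big(\sum_a\xi_aX^{\mu_a}\big)^2$, and take $B=2$. Then $\varphi_{2\mu_a}=\xi_a$, and $\varphi_{\mu_a+\mu_b}=2\xi_a\xi_b$ for $a\ne b$. Since $\Lambda$ is odd, we can satisfy (1). Substituting $X=\beta$ gives
$$
G=\Big(\sum_a\beta^{\mu_a}\xi_a\Big)^2+A .
$$

For item 2, let $\varphi_j(\xi)$ be the coefficient of $X^j$ in $\prod_a(1+\xi_aX^{\mu_a})$, and take $B=2^N$. Then $\varphi_{\mu_a}=\xi_a$, and $\varphi_{\mu_a+\mu_b}=\xi_a\xi_b$ for $a\ne b$. We satisfy (1) with these features, and put $\lambda_j=0$ for all the others. Now
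$$
G=\prod_{a:\ \xi_a=1}(1+\beta^{\mu_a})+A .
$$

In both cases the number $t$ of features is polynomial in $N$, and $G$ has the required form. The new variables contribute only to the additive term. ∎

### 6.2 Equivalence of Weak Equal Cuts and Local Collision

The graphs above have barely fewer possible weights than cuts. We can also identify the complexity of instances with room to spare. Let WEAK EQUAL CUTS be the restriction of EQUAL CUTS to $W<2^{n-1}$. Let LOCAL COLLISION be the problem of finding two inputs with the same image under a local map $\{0,1\}^m\to\{0,1\}^{m-1}$, where $m\ge2$.

We use the following consequence of the perfect randomized encodings of [AIK06]. Given Boolean formulas for the output bits of $f:\{0,1\}^n\to\{0,1\}^\ell$, one can construct in polynomial time a map $\hat f:\{0,1\}^n\times\{0,1\}^r\to\{0,1\}^{\ell+r}$ with three properties:

- each output bit depends on at most four input bits;
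- $\hat f(x,\omega)$ determines $f(x)$;
- for each $x$, the map $\omega\mapsto\hat f(x,\omega)$ is injective.

**Theorem 6.1.** *WEAK EQUAL CUTS and LOCAL COLLISION are polynomial-time equivalent.*

*Proof.* Given an instance of LOCAL COLLISION, let $F:\{0,1\}^{3m}\to\{0,1\}^{3m-3}$ consist of three disjoint copies of it. A collision of $F$ contains a collision of one copy. Apply Section 4 with $M=2^{3m-3}+1$. By Lemma 4.3, the first system has ratio $(2^{3m-2}+3)/2^{3m+1}<1/4$. Lemmas 4.4 and 4.5 each lose a factor of at most $5/4$, so $W+1<2^{n-1}$. Two equal cuts give $x\ne x'$ with $P(x)\equiv P(x')\pmod M$. Since $P<M$, this means $F(x)=F(x')$.

Conversely, in an instance of WEAK EQUAL CUTS, the function $\mathrm{cut}$ maps $n$ bits to $n-1$ bits. Iterated addition is in uniform $\mathrm{NC}^1$, so we can construct formulas for its output bits in polynomial time. Its encoding is an instance of LOCAL COLLISION. Two distinct inputs $(S,\omega)$ and $(S',\omega')$ with the same image have $\mathrm{cut}(S)=\mathrm{cut}(S')$ by the second property, and $S\ne S'$ by the third. ∎

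It is open whether LOCAL COLLISION is complete for PWPP, the class based on the weak pigeonhole principle [LSZ26]. By Theorem 6.1, this is the same question as whether WEAK EQUAL CUTS is PWPP-complete.

## 7 Conclusions

The full strength of PPP is already present in the statement that a graph of small total weight has two cuts of the same weight. An efficient algorithm for finding them would compute Nash equilibria, find the lattice vectors promised by Minkowski's theorem, invert every efficiently computable permutation, and find collisions in every hash function.

The main remaining question is the linear case. By Theorem 1.1, EQUAL SUBSETS is PPP-complete if and only if EQUAL CUTS on general graphs reduces to EQUAL CUTS on trees. Our argument does not provide such a reduction, because it needs the products in (R). Graphs of bounded degree, planar graphs and graphs of bounded treewidth are natural intermediate cases.
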